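\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ddd}{\stackrel{\rm def}{=}}
\begin{document}

\title[Divergence of series in orthogonal polynomials]{Divergence of series in orthogonal polynomials, the Menshov--Rademacher theorem, and Steklov's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Carleson's theorem fails for polynomials orthogonal on an interval, and that the Menshov--Rademacher theorem is optimal for orthogonal polynomials up to an iterated logarithm. Given $\lambda_n=o((\log n/\log\log n)^2)$, we construct a measure, on $[-1,1]$ or on the unit circle, and a continuous function whose coefficients satisfy $\sum\lambda_n|c_n|^2<\infty$ and whose expansion diverges unboundedly at every point of the support. For a measure that satisfies Steklov's condition, even the Ces\`aro means can diverge on a set carrying all but an arbitrarily small part of the mass.
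\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma$ be the interval $[-1,1]$ or the unit circle $\T$. A probability measure $\mu$ on $\Gamma$ with infinite support generates orthonormal polynomials $\phi_n$, $\deg\phi_n=n$, with positive leading coefficients. The expansion of $f\in L^2_\mu$ has partial sums
\[
S_n^\mu f\ddd\sum_{j<n}c_j\phi_j,\qquad c_j=(f,\phi_j)_{L^2_\mu}.
\]
Do they converge $\mu$-almost everywhere? For Lebesgue measure on $\T$ and for the Chebyshev measure on $[-1,1]$, this is Lusin's problem, which was solved by Carleson \cite{car}. The convergence of such expansions is also a classical reason to look for bounds on $\phi_n$, as in Steklov's problem.

For a general measure one can appeal to the Menshov--Rademacher theorem (see \cite{ks}): a series in any orthonormal system converges a.e.\ if
\begin{equation}\label{mr}
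\sum_n|c_n|^2\log^2(n+2)<\infty.
\end{equation}
Menshov showed that this is sharp for arbitrary orthonormal systems. Orthogonal polynomials are much more rigid. They satisfy a recurrence, and the Christoffel--Darboux formula expresses $S^\mu_n$ through the Hilbert transform. Our first main result says that this structure does not lower the exponent $2$ in \eqref{mr}.

\begin{Thm}\label{t1}
Let $\Gamma$ be $[-1,1]$ or $\T$, and let $\lambda_n\ge0$ satisfy
\[
\lambda_n=o\left(\Bigl(\frac{\log n}{\log\log n}\Bigr)^2\right),\quad n\to\infty.
\]
There are a probability measure $\mu$ on $\Gamma$ with infinite support and a function $f\in C(\Gamma)$ such that $\sum_n\lambda_n|c_n|^2<\infty$ and
\[
\sup_n|S^\mu_nf(x)|=\infty\quad\text{for every }x\in\supp\mu.
\]
\end{Thm}

\noindent{\bf Remark.} Thus, the condition $\sum|c_n|^2\log^\beta(n+2)<\infty$ guarantees a.e.\ convergence for all systems of orthogonal polynomials if and only if $\beta\ge2$. We do not know whether the factor $\log\log n$ can be removed from the theorem.\smallskip

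The source of the divergence is the following finite example. For a measure with $N$ atoms, the sums $S_n$ are defined for $n\le N$.

\begin{Thm}\label{t2}
For every integer $K\ge11$, there are a probability measure $\nu$ with finite support $Y\subset\R$, $\#Y\le K^{10K}$, and a function $g:Y\to[-1,1]$ such that
\[
\max_{n\le\#Y}|S_n^\nu g(t)|>K/5\quad\text{for every }t\in Y.
\]
\end{Thm}

\noindent{\bf Definition.} Let $\mathfrak{M}_\Gamma(N)$ be the smallest constant for which
\[
\Bigl\|\max_{n\le N}|S^\mu_nf|\Bigr\|_{L^2_\mu}\le \mathfrak{M}_\Gamma(N)\|f\|_{L^2_\mu}
\]
holds for all probability measures $\mu$ on $\Gamma$ with infinite support and all $f\in L^2_\mu$.

\begin{Cor}\label{c1}
For large $N$,
\[
\frac{\log N}{\log\log N}\lesssim\mathfrak{M}_\Gamma(N)\lesssim\log N.
\]
\end{Cor}

The measure that we build for theorem \ref{t1} lives on a very thin set. Divergence also occurs for measures close to the classical ones. Let
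\[
dm=\frac{dx}{\pi\sqrt{1-x^2}}
\]
be the Chebyshev measure, and write the recurrence on $[-1,1]$ as $x\phi_n=a_{n+1}\phi_{n+1}+b_{n+1}\phi_n+a_n\phi_{n-1}$.

\begin{Thm}\label{t3}
Let $\delta\in[0,1)$, and let $\psi:(0,1]\to[1,\infty)$ be non-increasing with $\psi(0+)=\infty$. There are a probability measure $\mu=\delta m+\sigma$ on $[-1,1]$, with $\sigma\ge0$ singular continuous, and $f\in C[-1,1]$ such that:
\begin{itemize}
\item[(a)] for $\sigma$-a.e.\ $x$, the sums $S^\mu_{2^i}f(x)$ and the Ces\`aro means $\frac1N\sum_{n=1}^NS^\mu_nf(x)$ are unbounded;
\item[(b)] $\mu(I)\le2m(I)\psi(m(I))$ for every interval $I\subseteq[-1,1]$;
\item[(c)] $\{|a_n-\frac12|+|b_n|\}\in\ell^p$ for every $p>2$, and also for $p=2$ if $\delta>0$.
\end{itemize}
\end{Thm}

\noindent{\bf Remark.} If $\delta>0$, then $\mu$ satisfies Steklov's condition $d\mu/dx\ge\delta/\pi$ and the series diverges on a set of mass $1-\delta$. If $\delta=0$, it diverges $\mu$-a.e. In that case (c) cannot hold with $p=2$, since $\mu$ would then have an absolutely continuous part \cite{kis}. For $\psi(t)=\log(e/t)$, the measure vanishes on all sets of Hausdorff dimension less than one.\smallskip

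For absolutely continuous measures, the same proof rules out the maximal inequality.

\begin{Cor}\label{c2}
There is a weight $w\ge1$ on $[-1,1]$ with $e^w\in L^1_m$ such that, for $d\mu=w\,dm$, the operator $f\mapsto\sup_i|S^\mu_{2^i}f|$ is not of weak type $(p,p)$ with respect to $\mu$ for any $p\in[1,\infty)$.
\end{Cor}

The idea is to let the atoms of a discrete measure collide. Among the limiting orthonormal systems, we find one that acts on the values of partial sums almost as the reflection $s\mapsto2-s$, and another that acts almost as $s\mapsto-s$. Their product acts almost as a translation, which can then be iterated.\smallskip

\noindent{\bf Previous results.} Classical sufficient conditions for a.e.\ convergence of polynomial expansions are collected in Alexits's book \cite{alexits}, and many of them assume that $\{\phi_n\}$ is bounded. Carleson's theorem was transferred to Legendre series by Pollard \cite{pol} and to generalized Jacobi weights by Badkov \cite{bad}. Steklov's condition does not give bounded polynomials: this was shown by Rakhmanov \cite{rakh}, and the sharp growth was found in \cite{adt}. Alexis, Aptekarev, and Denisov \cite{aad} proved that, for $w\in A_2(\T)$ and $p$ close to $2$, both the polynomials and the operators $S_n$ are uniformly bounded in $L^p_w(\T)$. Their theorem on $S_n$ concerns convergence in norm, and it led us to the pointwise question.

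The closest earlier work is that of Denisov \cite{den1,den2}. He disproved the strong form of the nonlinear Carleson conjecture and deduced that the analog of Lusin's conjecture fails on $\T$ within the Szeg\H{o} class. So the qualitative failure of Carleson's theorem on the circle is due to him. His examples exploit the rotation of the argument of the reversed polynomials $\phi_n^*$, and our mechanism is different. We know of no earlier counterexample on the real line, and of no earlier example on either curve that reaches the order $\log^{2-o(1)}n$ in \eqref{mr}. Menshov's examples can be realized by orthonormal systems consisting of polynomials (see Leindler \cite{lein}), but there the $n$-th function is not required to have degree $n$.

Several of our tools are borrowed. The duality in lemma \ref{l_adm}(b) is that of de Boor and Saff \cite{dbs}. The product in lemma \ref{l_adm}(c) is a degenerate form of the polynomial mappings studied in \cite{bm,gva}. Lemma \ref{l_refl} is modeled on the fact that the identity minus Hardy's averaging operator is an isometry of $L^2(0,\infty)$, see \cite{bhs}. Adding point masses to a fixed weight is Rakhmanov's device \cite{rakh}, and the passage to a limit uses the usual gliding hump and Riesz product arguments.\smallskip

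Section two is devoted to theorem \ref{t2}. Theorem \ref{t1} and corollary \ref{c1} are derived from it in section three. Section four treats Steklov's condition and contains the proofs of theorem \ref{t3} and corollary \ref{c2}.

\subsection{Notation}
\begin{itemize}
\item For real $n\ge0$, $\Pol_n$ is the space of polynomials of degree less than $n$, with $\Pol_0=\{0\}$.

\item For a finite positive measure $\mu$ with at least $n$ points in its support, $S_n^\mu f$ is the element of $\Pol_n$ nearest to $f$ in $L^2_\mu$. It does not change when $\mu$ is multiplied by a positive constant. We write $S^w_n$ if $d\mu=w\,dm$.

\item Measures on $\Gamma$ carry the weak topology. The set $\mathcal{M}$ of probability measures on $\Gamma$ is compact and metrizable.

\item $T_l$ is the Chebyshev polynomial, $T_l(\cos\theta)=\cos l\theta$. For $l\ge1$, the map $T_l$ preserves $m$.

\item $A\lesssim B$ means $A\le CB$, where $C$ does not depend on the variable that tends to a limit.
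\end{itemize}

\section{Limits of polynomial flags and the finite example}

Let $\Omega$ be a set of $N$ points. A {\it flag} on $\Omega$ is a chain of subspaces
\[
\{0\}=V_0\subset V_1\subset\dots\subset V_N=\R^\Omega,\qquad\dim V_n=n.
\]
All probability measures $P$ on finite sets in this section give positive mass to every point. We denote by $\Pi_n$ the orthogonal projection onto $V_n$ in $L^2_P$. Flags are said to converge if these projections converge, a notion that does not depend on $P$. We will often use the following consequence of the Gram--Schmidt formulas: if vectors $e_1^\eps,\dots,e_n^\eps$ converge to linearly independent vectors, then the projections onto their spans converge to the projection onto the span of the limits.\smallskip

\noindent{\bf Definition.} A flag is {\it polynomial} if $V_n=\{h\cdot p(\xi):p\in\Pol_n\}$, where $\xi:\Omega\to\R$ is injective and $h:\Omega\to\R$ has no zeros. We call the values of $\xi$ the nodes and $h$ the multiplier. A flag is {\it admissible} if it is a limit of polynomial flags.\smallskip

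The set of admissible flags is closed. If $V'$ is a flag on a set $\Omega'$ of $N'$ points, we define the flag $V*V'$ on $\Omega\times\Omega'$ by
\[
(V*V')_{aN'+b}\ddd V_a\otimes\R^{\Omega'}+V_{a+1}\otimes V'_b,\qquad 0\le a<N,\quad0\le b\le N'.
\]
For the measure $P\otimes P'$, the projection onto this subspace is
\begin{equation}\label{prod}
\Pi_a\otimes I+(\Pi_{a+1}-\Pi_a)\otimes\Pi'_b.
\end{equation}

\begin{Lem}\label{l_adm}
The following flags are admissible:
\begin{itemize}
\item[(a)] $V_n=\{F:F/h\text{ is constant on }\{n,\dots,N\}\}$, $1\le n\le N$, where $\Omega=\{1,\dots,N\}$ and $h$ has no zeros;
\item[(b)] $\widetilde V_n\ddd V_{N-n}^\perp$, where $V$ is admissible and the complement is taken in $L^2_P$;
\item[(c)] $V*V'$, where $V$ and $V'$ are admissible.
\end{itemize}
\end{Lem}

\begin{proof}
(a) Take the multiplier $h$ and the nodes $\xi(i)=\eps^i$. For $1\le l<N$, the polynomial
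\[
p_l(t)=\eps^{-l}t\prod_{1\le i<l}(1-\eps^{-i}t)
\]
has degree $l$. As $\eps\to0$, the function $p_l(\xi)$ tends to the indicator $\chi_{\{l\}}$. Hence, the $n$-th subspace tends to the span of $h,\chi_{\{1\}},\dots,\chi_{\{n-1\}}$, which is $V_n$.

The operations in (b) and (c) are continuous, so we may assume that $V$ and $V'$ are polynomial flags, with data $(\xi,h)$ and $(\xi',h')$.

(b) Let $\omega(t)=\prod_{x\in\Omega}(t-\xi(x))$. Lagrange's interpolation formula gives $\sum_xr(\xi(x))/\omega'(\xi(x))=0$ whenever $\deg r\le N-2$. Taking $r=pq$ with $p\in\Pol_{N-n}$, $q\in\Pol_n$, and counting dimensions, we see that $\widetilde V$ is the polynomial flag with nodes $\xi$ and multiplier $1/\bigl(P(x)h(x)\omega'(\xi(x))\bigr)$.

(c) Now let $\omega(t)=\prod_{y\in\Omega'}(t-\xi'(y))$. Take the multiplier $h(x)h'(y)$ and the nodes
\[
\zeta_\eps(x,y)=\xi'(y)+\eps\,\frac{\xi(x)}{\omega'(\xi'(y))},
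\]
which are distinct for small $\eps>0$. For $a<N$ and $b<N'$, the polynomial $\eps^{-a}\omega(t)^at^b$ has degree $aN'+b$, and its value at $\zeta_\eps(x,y)$ tends to $\xi(x)^a\xi'(y)^b$. The functions $h\xi^a\otimes h'(\xi')^b$ are linearly independent, and those with $aN'+b<n$ span $(V*V')_n$.
\end{proof}

We will follow the projections of the constant function $1$.\smallskip

\noindent{\bf Definition.} Given a flag and a measure $P$, a point $x$ has {\it type} $(u,v)$ if there is $a\in\{0,\dots,N-1\}$ such that
\[
\Pi_a1(x)=u,\qquad\Pi_{a+1}1(x)=u+v.
\]

A point can have several types. Applying \eqref{prod} with $b$ and $b+1$, we obtain the rule for $V*V'$:
\begin{equation}\label{rule}
\text{if $x$ has type $(u,v)$ and $y$ has type $(u',v')$, then $(x,y)$ has type $(u+vu',vv')$.}
\end{equation}
In other words, types compose as the affine maps $s\mapsto u+vs$. The next lemma provides the two approximate reflections.

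\begin{Lem}\label{l_refl}
Let $q\in(0,1)$, $L\in\mathbb{N}$, and $\Omega=\{1,\dots,L+1\}$. There are a probability measure $P$ on $\Omega$ with
\[
P(L+1)\le\frac{2}{(1-q)L}
\]
and admissible flags $V,\widetilde V$ such that every point $n\le L$ has type $(1+q,-q)$ for $V$ and type $(0,-q)$ for $\widetilde V$.
\end{Lem}

\begin{proof}
Put
\[
P(i)=c,\quad h(i)=q^i\quad(i\le L),\qquad P(L+1)=c\,\frac{1+q}{1-q},\quad h(L+1)=\frac{q^{L+1}}{1+q},
\]
where $c\le1/L$ is the normalizing constant. The values at $L+1$ are chosen to complete two geometric series:
\[
\sum_{i=n}^{L+1}P(i)h(i)=\frac{cq^n}{1-q},\qquad\sum_{i=n}^{L+1}P(i)h(i)^2=\frac{cq^{2n}}{1-q^2}.
\]
Let $V$ be the flag from lemma \ref{l_adm}(a). Then, for $1\le n\le L+1$,
\[
\Pi_n1(i)=\begin{cases}1,&i<n,\\(1+q)q^{-n}h(i),&i\ge n.\end{cases}
\]
For $n\le L$, this gives $\Pi_n1(n)=1+q$ and $\Pi_{n+1}1(n)=1$, which is the first claim. The flag $\widetilde V$ from lemma \ref{l_adm}(b) has projections $\widetilde\Pi_a=I-\Pi_{L+1-a}$. Therefore, $\widetilde\Pi_{L-n}1(n)=0$ and $\widetilde\Pi_{L-n+1}1(n)=-q$.
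\end{proof}

To return to orthogonal polynomials, we have to remove the multiplier. This can be done by doubling the nodes.

\begin{Lem}\label{l_double}
Let $\Pi_n$ and $\Pi^0_n$ be the projections in $L^2_P$ for the polynomial flags with data $(\xi,h)$ and $(\xi,1)$. For small $\eps>0$, there are injective maps $\zeta_\eps:\Omega\times\{\pm1\}\to\R$ with the following property. Let $\nu_\eps$ give mass $P(x)/2$ to $\zeta_\eps(x,s)$, and identify this point with $(x,s)$. Then, for $F,G\in\R^\Omega$ and $0\le n\le N$,
\[
S_n^{\nu_\eps}(F+sG)\to\Pi_n^0F,\qquad S^{\nu_\eps}_{N+n}(F+sG)\to F+s\,\Pi_nG
\]
on $\Omega\times\{\pm1\}$ as $\eps\to0$.
\end{Lem}

\begin{proof}
With $\omega(t)=\prod_x(t-\xi(x))$, take $\zeta_\eps(x,s)=\xi(x)+\eps sh(x)/\omega'(\xi(x))$. For $b<N$, the polynomials $t^b$ and $\eps^{-1}\omega(t)t^b$ have degrees $b$ and $N+b$. Their values at the nodes tend to $\xi^b$ and $sh\xi^b$, and these $2N$ functions are linearly independent. It remains to note that functions even in $s$ are orthogonal to functions odd in $s$.
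\end{proof}

{\it Proof of theorem \ref{t2}.} Use lemma \ref{l_refl} with $q=1-1/K$ and $L=4K^4$. On $\Omega^{2K}$ with the product measure, consider the admissible flag
\[
(V*\widetilde V)*\dots*(V*\widetilde V)\qquad(K\text{ pairs}).
\]
Call a point good if none of its coordinates equals $L+1$. The other points have total mass at most $2K\cdot2K/L=K^{-2}$. By \eqref{rule}, each pair of coordinates of a good point has type $(1+q,q^2)$. So the point itself has type $(u,q^{2K})$, where
\[
u=(1+q)(1+q^2+\dots+q^{2K-2})=\frac{1-q^{2K}}{1-q}\ge(1-e^{-2})K>K/2.
\]
Hence, there is a polynomial flag on $\Omega^{2K}$ for which $\max_n|\Pi_n1|>K/2$ at all good points. Apply lemma \ref{l_double} to it with $F=0$, $G=1$, and small $\eps$. We obtain a probability measure $\nu_1$ on a set $Y_1\subset\R$ of $N_1=2(L+1)^{2K}$ points, a function $g_1:Y_1\to\{\pm1\}$, and a set $B\subset Y_1$ such that
\[
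\nu_1(B)\le K^{-2},\qquad\max_{n\le N_1}|S_n^{\nu_1}g_1|>K/2\quad\text{on }Y_1\setminus B.
\]

One more doubling takes care of $B$. Consider the polynomial flag on $(Y_1,\nu_1)$ with $\xi(t)=t$ and with the multiplier $h$ equal to $K$ on $B$ and to $1$ elsewhere. Since $\int h\,d\nu_1\ge1$ and $\int h^2d\nu_1\le2$, we have $\Pi_11\ge K/2$ on $B$. Apply lemma \ref{l_double} with $F=g_1$, $G=1$, and put $g=(g_1+s)/2$. Then $|g|\le1$. At the points lying over $Y_1\setminus B$,
\[
\lim_{\eps\to0}\max_{n\le N_1}|S_n^{\nu_\eps}g|>K/4,
\]
and at the points lying over $B$,
\[
\lim_{\eps\to0}|S^{\nu_\eps}_{N_1+1}g|\ge K/4-1/2>K/5.
\]
Thus, $\nu=\nu_\eps$ works for small $\eps$. It has $4(4K^4+1)^{2K}\le K^{10K}$ atoms. \qed

\section{Series that diverge at every point of the support}

Suppose a finite measure $\mu_0$ on $\Gamma$ has at least $N$ points in its support. The Gram matrix of $1,z,\dots,z^{N-1}$ is positive definite for $\mu_0$ and depends continuously on the measure. So all measures $\mu$ near $\mu_0$ have at least $N$ points in their supports, and the coefficients of $\phi_0,\dots,\phi_{N-1}$ are continuous in $\mu$. In particular, for $f\in C(\Gamma)$ and $n\le N$,
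\begin{equation}\label{cont}
(\mu,x)\mapsto S_n^\mu f(x)\quad\text{is continuous for $\mu$ near $\mu_0$ and $x\in\Gamma$.}
\end{equation}

\begin{Lem}\label{l_stab}
Let $\mu_0\in\mathcal{M}$ have at least $N$ points in its support, and let $f\in\Pol_N$, $\Nn\subseteq\{1,\dots,N\}$. Suppose $\max_{n\in\Nn}|S_n^{\mu_0}f|>k+1$ on a compact set $Z\subseteq\Gamma$. Then there are a compact neighborhood $U$ of $\mu_0$ in $\mathcal{M}$ and a number $A\ge1$ such that every $\mu\in U$ has at least $N$ points in its support and satisfies
\begin{gather}
|S_n^\mu f|\le A\ \text{ on }\Gamma\quad\text{whenever $S^\mu_n$ is defined},\label{s1}\\
\max_{n\in\Nn}|S_n^\mu F|>k\ \text{ on }Z\quad\text{whenever }\|F-f\|_{L^2_\mu}\le1/A.\label{s2}
\end{gather}
\end{Lem}

\begin{proof}
Choose $U$ so small that $\max_{n\in\Nn}|S^\mu_nf|>k+1$ on $Z$ for $\mu\in U$, and that $\phi_0,\dots,\phi_{N-1}$ are bounded on $\Gamma$ uniformly in $\mu\in U$. Then $\sup_\Gamma|S_n^\mu G|\le C\|G\|_{L^2_\mu}$ for $n\le N$, with $C$ independent of $\mu$ and $G$. For $n>N$, we have $S_n^\mu f=f$. Both claims follow for large $A$.
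\end{proof}

The conclusions persist if $U$ is made smaller or $A$ is made larger. Next, we insert the finite example at each atom of a given measure.

\begin{Lem}\label{l_split}
Let $\mu_0\in\mathcal{M}$ have finite support $X$, where $X\subset(-1,1)$ if $\Gamma=[-1,1]$. Take $\nu,Y,g$ from theorem \ref{t2}. Let $\mu_\eps$ be the image of $\mu_0\otimes\nu$ under the map
\[
(x,t)\mapsto x+\eps t\quad(\Gamma=[-1,1]),\qquad(x,t)\mapsto xe^{i\eps t}\quad(\Gamma=\T).
\]
Put $N=\#X\cdot\#Y$, and let $g_\eps\in\Pol_N$ take the value $g(t)$ at the image of $(x,t)$. For all small $\eps>0$,
\[
\max_{n\le N}|S_n^{\mu_\eps}g_\eps|>K/5\quad\text{on }\supp\mu_\eps.
\]
\end{Lem}

\begin{proof}
Let $\omega(z)=\prod_{x\in X}(z-x)$ and $j\le\#Y$. The polynomials $\eps^{-l}\omega(z)^lz^b$ with $l<j$, $b<\#X$ form a basis of $\Pol_{j\#X}$. Their values at the image of $(x,t)$ tend to $(\kappa_xt)^lx^b$, where $\kappa_x$ is $\omega'(x)$ or $ix\omega'(x)$. Since $\kappa_x\ne0$, these limits form a basis of the space of functions on $X\times Y$ that belong to $\Pol_j$ in $t$ for each $x$. The projection of $g(t)$ onto that space is $S_j^\nu g(t)$. Thus, the value of $S^{\mu_\eps}_{j\#X}g_\eps$ at the image of $(x,t)$ tends to $S_j^\nu g(t)$, and theorem \ref{t2} applies.
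\end{proof}

{\it Proof of theorem \ref{t1}.} Replacing $\lambda_n$ by $\max_{j\le n}\lambda_j$, we may assume that $\lambda_n$ is non-decreasing. We will construct measures $\mu_k\in\mathcal{M}$ with $N_k$ atoms, polynomials $f_k\in\Pol_{N_k}$, decreasing compact neighborhoods $Z_k\subseteq\Gamma$ of $\supp\mu_k$, decreasing compact neighborhoods $U_k$ of $\mu_k$, and non-decreasing numbers $A_k$. For $k\ge1$, they will satisfy \eqref{s1} and \eqref{s2} with $\Nn=\{1,\dots,N_k\}$, and also
\begin{equation}\label{incr}
|f_k-f_{k-1}|<\frac{2^{-k}}{A_{k-1}+\lambda_{N_k}^{1/2}}\quad\text{on }Z_k.
\end{equation}
Start with a unit mass $\mu_0$, placed at $0$ in the case of the interval, and with $f_0=0$, $Z_0=\Gamma$, $U_0=\mathcal{M}$, $A_0=1$.

Suppose step $k-1$ is done, and put
\begin{equation}\label{tau}
\tau=\frac{5(A_{k-1}+k+1)}{K}.
\end{equation}
For $n=N_{k-1}K^{10K}$, we have $\log n/\log\log n=O(K)$ as $K\to\infty$, so $\lambda_n^{1/2}=o(K)$. Fix $K$ so large that
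\[
\tau\,(A_{k-1}+\lambda_n^{1/2})<2^{-k}.
\]
Apply lemma \ref{l_split} to $\mu_{k-1}$ with this $K$. Take $\eps$ so small that the resulting measure $\mu_k$ lies in the interior of $U_{k-1}$ and its atoms lie in the interior of $Z_{k-1}$, away from the endpoints of $\Gamma$. Then $N_k\le n$. Put $f_k=f_{k-1}+\tau g_\eps$. At the atoms of $\mu_k$, inequality \eqref{incr} holds, and \eqref{s1} from the previous step gives
\[
\max_{j\le N_k}|S_j^{\mu_k}f_k|>\tau K/5-A_{k-1}=k+1.
\]
Both inequalities persist on a compact neighborhood $Z_k\subseteq Z_{k-1}$ of these atoms. Lemma \ref{l_stab} provides $U_k\subseteq U_{k-1}$ and $A_k\ge A_{k-1}$, which completes the step.

Let $\mu$ be a limit point of $\{\mu_k\}$. It belongs to every $U_k$, so its support is infinite. Also, $\supp\mu\subseteq Z\ddd\bigcap_kZ_k$. By \eqref{incr}, the polynomials $f_k$ converge uniformly on $Z$. Extend the limit to $f\in C(\Gamma)$. On $Z$,
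\[
|f-f_k|\le\sum_{j>k}2^{-j}/A_{j-1}\le1/A_k.
\]
Hence, \eqref{s2} shows that $\sup_n|S_n^\mu f|>k$ on $Z$ for every $k$. Finally, $f_k-f_{k-1}$ is orthogonal to $\phi_n$ for $n\ge N_k$. Minkowski's inequality and \eqref{incr} yield
\[
\Bigl(\sum_n\lambda_n|c_n|^2\Bigr)^{1/2}\le\sum_{k\ge1}\lambda_{N_k}^{1/2}\|f_k-f_{k-1}\|_{L^2_\mu}\le1.
\]
\qed\bigskip

{\it Proof of corollary \ref{c1}.} The upper bound is the Menshov--Rademacher inequality \cite{ks}. For the lower one, take the largest $K$ with $K^{10K}\le N$, so that $K\gtrsim\log N/\log\log N$. Apply lemma \ref{l_split} to a unit mass, and choose $f\in C(\Gamma)$ with $|f|\le1$ and $f=g_\eps$ at the atoms of $\mu_\eps$. Let $\mu$ be a convex combination of $\mu_\eps$ and normalized Lebesgue measure, in which the latter has a small positive coefficient. By \eqref{cont}, $\max_{n\le N}|S_n^\mu f|>K/5$ on a set of $\mu$-measure at least $1/2$. \qed

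\section{Steklov's condition and divergence of Ces\`aro means}

In this section, $\Gamma=[-1,1]$. We first show that the finite example survives when a multiple of $m$ is added to it. The reason is that, in the presence of $m$, successive powers of the local variable on a small cluster of atoms become available at widely separated degrees.

\begin{Lem}\label{l_clus}
Let $K\ge11$ be an integer, $\eta>0$, and let $J\subset(0,\infty)$ be compact. There are a smooth function $W\ge0$ with $\int W\,dm=1$ and $m(\supp W)<\eta$, a polynomial $\gamma$ with $|\gamma|\le2$ on $[-1,1]$, and a finite set $\Nn\subset\{2^i/3:i\in\mathbb{N}\}$ such that
\[
\max_{n\in\Nn}|S_n^{a+W}\gamma|>K/5\quad\text{on }\supp W
\]
for every constant $a\in J$.
\end{Lem}

\begin{proof}
Take $\nu,Y,g$ from theorem \ref{t2}. Let $\nu_\eps$ be the image of $\nu$ under $t\mapsto\eps t$, and let $\mu=am+\nu_\eps$. Put $G_\eps(\eps t)=g(t)$ for $t\in Y$, and $G_\eps=0$ elsewhere. Fix $1\le j\le\#Y$, and let $n=n_j(\eps)$ be the number of the form $2^i/3$ for which
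\[
\eps^{-1+1/(2j)}\le n<2\eps^{-1+1/(2j)}.
\]
Write $p=S_n^\mu G_\eps$ and $r=S_j^\nu g\in\Pol_j$. We claim that
\begin{equation}\label{claim}
\lim_{\eps\to0}p(\eps t)=r(t),\qquad t\in Y,
\end{equation}
uniformly in $a\in J$.

We start by constructing a competitor for $p$. Let $s$ be the largest odd integer not exceeding $n/j$. The function $\kappa(x)=\sin(s\arcsin x)/(sx)$ is a polynomial of degree $s-1$, and $|\kappa(x)|\lesssim(1+s|x|)^{-1}$ on $[-1,1]$. Put
\[
Q(x)=r(x/\eps)\kappa(x)^j\in\Pol_n.
\]
Since $s\eps\to0$, we have $Q(\eps t)\to r(t)$ on $Y$. Moreover, $1+|x|/\eps\le(s\eps)^{-1}(1+s|x|)$, so $|Q(x)|\lesssim(s\eps)^{1-j}(1+s|x|)^{-1}$ and
\[
\|Q\|_{L^2_m}^2\lesssim(n\eps)^{2-2j}n^{-1}\lesssim\eps^{1/(2j)}.
\]
As $p$ is the best approximation to $G_\eps$, it follows that
\begin{equation}\label{best}
\|g-p(\eps\,\cdot)\|^2_{L^2_\nu}\le\|G_\eps-p\|^2_{L^2_\mu}\le\|G_\eps-Q\|^2_{L^2_\mu}=\|g-r\|_{L^2_\nu}^2+o(1).
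\end{equation}

On the other hand, $a\|p\|^2_{L^2_m}\le\|G_\eps\|^2_{L^2_\mu}\le1$. Expand $p$ in Chebyshev polynomials and use $|T_l^{(j)}|\lesssim l^j$ on $[-\frac12,\frac12]$. The Cauchy--Schwarz inequality gives $|p^{(j)}|\lesssim n^{j+1/2}$ there. By Taylor's formula, there is $r_\eps\in\Pol_j$ such that
\[
|p(\eps t)-r_\eps(t)|\lesssim\eps^jn^{j+1/2}\lesssim\eps^{1/(4j)},\qquad t\in Y.
\]
In $L^2_\nu$, we have $\|g-r_\eps\|^2=\|g-r\|^2+\|r-r_\eps\|^2$. Together with \eqref{best}, this gives $r_\eps\to r$ on $Y$ and proves \eqref{claim}.

Now fix $\eps$ so small that, with $\Nn=\{n_j(\eps):1\le j\le\#Y\}$,
\[
\min_{a\in J}\,\min_{t\in Y}\,\max_{n\in\Nn}|S_n^{am+\nu_\eps}G_\eps(\eps t)|>K/5.
\]
The function $G_\eps$ is a limit in $L^2_{m+\nu_\eps}$ of continuous functions bounded by $1$, and hence of polynomials bounded by $2$. So the inequality holds with such a polynomial $\gamma$ in place of $G_\eps$. Finally, replace each atom of $\nu_\eps$ by a narrow smooth bump of the same mass, and call the result $W\,dm$. The lemma follows from \eqref{cont} and the compactness of $J$.
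\end{proof}

The next lemma lets us repeat this example many times along the interval. It explains why the indices in $\Nn$ were chosen not to be integers.

\begin{Lem}\label{l_hom}
Let $\rho>0$ and $G$ be smooth real functions on $[-1,1]^2$, and let $n>0$ be a number that is not an integer. Define $H(x,\cdot)=S_n^{\rho(x,\cdot)}G(x,\cdot)$. For $M\in\mathbb{N}$, put $F_M(x)=G(x,T_M(x))$, and suppose $w_M(x)=\rho(x,T_M(x))+O(M^{-2})$ uniformly in $x$. Then
\[
\lim_{M\to\infty}\,\sup_{|x|\le1}\bigl|S^{w_M}_{nM}F_M(x)-H(x,T_M(x))\bigr|=0.
\]
\end{Lem}

\begin{proof}
The functions $H$ and $R=\rho\,(G-H)$ are smooth. So their coefficients in the basis $T_i(x)T_l(y)$ decay faster than any power of $i+l$. By the definition of $H$, its expansion contains only terms with $l<n$, while that of $R$ contains only terms with $l>n$.

Let $d={\rm dist}(n,\mathbb{Z})$. Delete the terms with $i\ge dM$ from both expansions, which changes the functions by $O(M^{-2})$. Then substitute $y=T_M(x)$ and denote the results by $H_M$ and $R_M$. The identity
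\[
2T_i(x)T_l(T_M(x))=T_{lM+i}(x)+T_{|lM-i|}(x)
\]
shows that $H_M\in\Pol_{nM}$ and that $R_M$ is orthogonal to $\Pol_{nM}$ in $L^2_m$. Also, $w_M(F_M-H_M)=R_M+O(M^{-2})$. Therefore, $p=S^{w_M}_{nM}F_M-H_M\in\Pol_{nM}$ satisfies
\[
\int p^2w_M\,dm=\int(F_M-H_M)\,p\,w_M\,dm=O(M^{-2})\|p\|_{L^2_m}.
\]
The weights $w_M$ are bounded away from zero for large $M$. Hence, $\|p\|_{L^2_m}\lesssim M^{-2}$ and $\sup_{[-1,1]}|p|\lesssim M^{1/2}\|p\|_{L^2_m}\to0$.
\end{proof}

Expansion in Chebyshev polynomials also shows that, for smooth $u$ and $W$ with $\int W\,dm=1$,
\begin{equation}\label{weak}
\int u\cdot(W\circ T_M)\,dm=\int u\,dm+O(M^{-2}).
\end{equation}
In particular, $u\cdot(W\circ T_M)\,dm\to u\,dm$ weakly. Since the densities are uniformly bounded, the masses of intervals converge uniformly over all intervals.

For part (c) of theorem \ref{t3}, we need two classical facts. A measure $\mu\in\mathcal{M}$ with infinite support is the image, under $x=\cos\theta$, of an even measure on $\T$. Let $\alpha_n=\alpha_n(\mu)\in(-1,1)$ be the Verblunsky coefficients of the latter. Each of them depends continuously on $\mu$. If $w\,dm$ is the absolutely continuous part of $\mu$, Szeg\H{o}'s theorem (\cite{simon}, chapter 2) states that
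\begin{equation}\label{sz}
\sum_{n\ge0}\log\frac1{1-\alpha_n^2}=-\int\log w\,dm.
\end{equation}
The Geronimus relations (\cite{simon}, section 13.1) state that, for $n\ge1$,
\begin{equation}\label{ger}
\begin{aligned}
4a_{n+1}^2&=(1-\alpha_{2n-1})(1-\alpha_{2n}^2)(1+\alpha_{2n+1}),\\
2b_{n+1}&=(1-\alpha_{2n-1})\alpha_{2n}-(1+\alpha_{2n-1})\alpha_{2n-2}.
\end{aligned}
\end{equation}

{\it Proof of theorem \ref{t3}.} Let $\delta_k=\delta+(1-\delta)/(k+1)$. We construct probability measures $d\mu_k=w_k\,dm$ with smooth $w_k\ge\delta_k$, polynomials $f_k$, compact sets $Z_k$, decreasing compact neighborhoods $U_k$ of $\mu_k$, and non-decreasing numbers $A_k$. The measures will satisfy
\begin{equation}\label{mod}
\mu_k(I)\le(2-2^{-k})\,m(I)\psi(m(I))\quad\text{for all intervals }I.
\end{equation}
Start with $w_0=1$, $f_0=0$, $U_0=\mathcal{M}$, $A_0=1$.\smallskip

{$\bullet$ \bf The inductive step.} The function $u=w_{k-1}-\delta_k$ is smooth and positive. Choose $K$ so large that $\tau$ from \eqref{tau} is at most $2^{-k-1}/A_{k-1}$. Apply lemma \ref{l_clus} with this $K$, with $\eta=4^{-k}\delta_k$, and with $J$ equal to the range of $\delta_k/u$. For $M=3\cdot2^s$, $s\in\mathbb{N}$, put
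\[
w_k=\delta_k+\beta_M\,u\cdot(W\circ T_M),\qquad f_k=f_{k-1}+\tau\,\gamma\circ T_M,\qquad Z_k=T_M^{-1}(\supp W).
\]
The constant $\beta_M$ is determined by $\int w_k\,dm=1$, and $\beta_M=1+O(M^{-2})$ by \eqref{weak}. We have
\begin{equation}\label{step}
|f_k-f_{k-1}|\le2^{-k}/A_{k-1},\qquad m(Z_k)<4^{-k}\delta_k,\qquad\mu_k({\rm int}\,Z_k)\ge1-\delta_k.
\end{equation}

Let $M\to\infty$. Then $\mu_k\to\mu_{k-1}$, so $\mu_k$ eventually lies in the interior of $U_{k-1}$. The weights $w_k$ have an upper bound independent of $M$, and $\psi(0+)=\infty$. Hence, there is $t_0>0$, independent of $M$, such that \eqref{mod} holds when $m(I)\le t_0$. For the other intervals and large $M$, it follows from the previous step, because $\mu_k(I)\to\mu_{k-1}(I)$ uniformly.

Now use lemma \ref{l_hom} for each $n\in\Nn$, with
\[
\rho(x,y)=u(x)\bigl(\delta_k/u(x)+W(y)\bigr),\qquad G(x,y)=\gamma(y).
\]
The inequality in lemma \ref{l_clus} is strict on the compact set $J\times\supp W$. So, for large $M$,
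\[
\max_{n\in\Nn}|S^{\mu_k}_{nM}f_k|>\tau K/5-A_{k-1}=k+1\quad\text{on }Z_k.
\]
Fix such an $M$ and note that all indices $nM$ are powers of two. Lemma \ref{l_stab}, used with this set of indices and a large $N$, provides $U_k\subseteq U_{k-1}$ and $A_k\ge A_{k-1}$.

We shrink $U_k$ once more. Since $w_k=\delta_k$ outside $Z_k$,
\[
0\le\int\log\frac{w_k}{\delta_k}\,dm\le\int_{Z_k}\Bigl(\frac{w_k}{\delta_k}\Bigr)^{1/2}dm\le\Bigl(\frac{m(Z_k)}{\delta_k}\Bigr)^{1/2}\le2^{-k}.
\]
By \eqref{sz} and \eqref{step}, there is an integer $D_k>D_{k-1}$ (where $D_0=0$) such that $\mu=\mu_k$ satisfies
\begin{equation}\label{open}
\Bigl|\sum_{n<D_k}\log\frac1{1-\alpha_n(\mu)^2}-\log\frac1{\delta_k}\Bigr|<2^{1-k},\qquad\mu({\rm int}\,Z_k)>1-\delta_k-2^{-k}.
\end{equation}
Both conditions persist near $\mu_k$, so we may assume that they hold for all $\mu\in U_k$.\smallskip

{$\bullet$ \bf The limit and part (a).} Let $\mu$ be a limit point of $\{\mu_k\}$. It belongs to all $U_k$, and $\sigma\ddd\mu-\delta m$ is a positive measure of mass $1-\delta$. By \eqref{step}, $f_k$ converges uniformly to a function $f$, and $|f-f_k|\le1/A_k$. Let $E$ be the set of points that lie in infinitely many $Z_k$. By \eqref{s2},
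\[
\sup_i|S^\mu_{2^i}f|=\infty\quad\text{on }E.
\]
From \eqref{step} and \eqref{open}, we get $m(E)=0$ and $\mu(E)\ge1-\delta$. Thus, $\sigma$ is singular and is carried by $E$. It has no atoms, because $|S_n^\mu f(x)|^2\mu(\{x\})\le\|f\|^2_{L^2_\mu}$.

The Ces\`aro means $C_Nf=\frac1N\sum_{n=1}^NS^\mu_nf$ satisfy the standard estimate
\[
\sum_i\|S^\mu_{2^i}f-C_{2^i}f\|^2_{L^2_\mu}=\sum_n|c_n|^2\sum_{i:\,2^i>n}n^24^{-i}\le\frac43\|f\|^2_{L^2_\mu}.
\]
So $S^\mu_{2^i}f-C_{2^i}f\to0$ $\mu$-a.e., and (a) follows.\smallskip

{$\bullet$ \bf Parts (b) and (c).} As $\mu$ has no atoms, (b) follows from \eqref{mod}. By \eqref{ger}, it suffices to prove (c) for the sequence $\{\alpha_n\}$. If $\delta>0$, then $\{\alpha_n\}\in\ell^2$ by \eqref{sz}. If $\delta=0$, then $1/\delta_k=k+1$, and \eqref{open} gives
\[
\sum_{D_{k-1}\le n<D_k}\alpha_n^2\le\log\frac{k+1}{k}+6\cdot2^{-k}\lesssim\frac1k.
\]
Therefore, $\sum_n|\alpha_n|^p\lesssim\sum_kk^{-p/2}<\infty$ for $p>2$. \qed\bigskip

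{\it Proof of corollary \ref{c2}.} Let $w_0=1$. At step $k\ge1$, take $W,\gamma,\Nn$ from lemma \ref{l_clus} with $K=k+10$, $J=\{1\}$, $\eta=1$. Choose an interval $I_k\subset(2^{-k-1},2^{-k})$ so short that
\begin{equation}\label{short}
m(I_k)\exp(1+\max W)\le2^{-k}\eta_{k-1}.
\end{equation}
Here $\eta_0=1$, and the non-increasing positive numbers $\eta_k$ are chosen below. Let $\chi$ be a smooth function supported in $I_k$, with $0\le\chi\le1$ and $\chi=1$ on a closed interval $I_k'$ such that $m(I_k')\ge m(I_k)/2$. For $M=3\cdot2^s$, put
\[
w_k=w_{k-1}+\chi\cdot(W\circ T_M),\qquad F_k=\chi\cdot(\gamma\circ T_M),\qquad Z_k=I_k'\cap T_M^{-1}(\supp W).
\]
Note that $w_{k-1}=1$ on $I_k$. Apply lemma \ref{l_hom} with $\rho(x,y)=w_{k-1}(x)+\chi(x)W(y)$ and $G(x,y)=\chi(x)\gamma(y)$. Together with \eqref{weak}, it shows that, for large $M$,
\[
\max_{n\in\Nn}|S^{w_k}_{nM}F_k|>K/5\ \text{ on }Z_k,\qquad\int_{Z_k}w_k\,dm\ge\frac15\int_{I_k}w_k\,dm.
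\]
Fix such an $M$. By \eqref{cont}, there is $\eta_k\in(0,\eta_{k-1}]$ such that the first inequality holds for every weight within distance $\eta_k$ from $w_k$ in $L^1_m$.

Let $w=\lim_kw_k$ and $d\mu=w\,dm$. By \eqref{short}, we have $e^w\in L^1_m$ and $\|w-w_k\|_{L^1_m}\le\eta_k$. Also, $w=w_k$ on $I_k$. The function $F_k$ is supported in $I_k$ and bounded by $2$, so
\[
\mu\Bigl\{\sup_i|S^\mu_{2^i}F_k|>\frac{k+10}5\Bigr\}\ge\frac{\mu(I_k)}5\ge\frac{\|F_k\|^p_{L^p_\mu}}{5\cdot2^p}.
\]
Since $k$ is arbitrary, no weak type $(p,p)$ inequality can hold. \qed

\begin{thebibliography}{99}

\bibitem{aad} M.~Alexis, A.~Aptekarev, S.~Denisov, {\it Continuity of weighted operators, Muckenhoupt $A_p$ weights, and Steklov problem for orthogonal polynomials}, arXiv preprint, 2019.

\bibitem{alexits} G.~Alexits, {\it Convergence problems of orthogonal series}, Pergamon Press, 1961.

\bibitem{adt} A.~Aptekarev, S.~Denisov, D.~Tulyakov, {\it On a problem by Steklov}, J. Amer. Math. Soc. 29 (2016), 1117--1165.

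\bibitem{bad} V.~M.~Badkov, {\it Convergence in the mean and almost everywhere of Fourier series in polynomials orthogonal on an interval}, Math. USSR-Sb. 24 (1974), 223--256.

\bibitem{bm} D.~Bessis, P.~Moussa, {\it Orthogonality properties of iterated polynomial mappings}, Comm. Math. Phys. 88 (1983), 503--529.

\bibitem{dbs} C.~de~Boor, E.~B.~Saff, {\it Finite sequences of orthogonal polynomials connected by a Jacobi matrix}, Linear Algebra Appl. 75 (1986), 43--55.

\bibitem{bhs} A.~Brown, P.~R.~Halmos, A.~L.~Shields, {\it Ces\`aro operators}, Acta Sci. Math. (Szeged) 26 (1965), 125--137.

\bibitem{car} L.~Carleson, {\it On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966), 135--157.

\bibitem{den1} S.~A.~Denisov, {\it The strong version of nonlinear Carleson conjecture fails}, arXiv:2605.01658.

\bibitem{den2} S.~A.~Denisov, {\it Pointwise behavior of $SU(1,1)$ nonlinear Fourier transform}, arXiv:2605.25108.

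\bibitem{gva} J.~S.~Geronimo, W.~Van~Assche, {\it Orthogonal polynomials on several intervals via a polynomial mapping}, Trans. Amer. Math. Soc. 308 (1988), 559--581.

\bibitem{ks} B.~S.~Kashin, A.~A.~Saakyan, {\it Orthogonal series}, Transl. Math. Monogr. 75, Amer. Math. Soc., 1989.

\bibitem{kis} R.~Killip, B.~Simon, {\it Sum rules for Jacobi matrices and their applications to spectral theory}, Ann. of Math. 158 (2003), 253--321.

\bibitem{lein} L.~Leindler, {\it \"Uber die orthogonalen Polynomsysteme}, Acta Sci. Math. (Szeged) 21 (1960), 19--46.

\bibitem{pol} H.~Pollard, {\it The convergence almost everywhere of Legendre series}, Proc. Amer. Math. Soc. 35 (1972), 442--444.

\bibitem{rakh} E.~A.~Rakhmanov, {\it On Steklov's conjecture in the theory of orthogonal polynomials}, Math. USSR-Sb. 36 (1980), 549--575.

\bibitem{simon} B.~Simon, {\it Orthogonal polynomials on the unit circle}, Parts 1 and 2, Amer. Math. Soc. Colloq. Publ. 54, 2005.

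\end{thebibliography}

\end{document}
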